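\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\sxs}{S^2\times S^2}
\newcommand{\id}{\mathrm{id}}

\title{Pin(2)-equivariant K-theory and stabilizations of exotic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Furuta-type inequality for non-spin four-manifolds that carry a cube of embedded spheres. The proof uses a Pin(2)-equivariant family of Seiberg--Witten type equations joining conjugate spin$^c$ structures on a blow-up. As an application, for every $n$ we construct a diffeomorphism of a compact simply connected four-manifold that is topologically isotopic to the identity, but is not smoothly isotopic to it after $n$ stabilizations by $\sxs$.
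\end{abstract}
\maketitle

\section{Introduction}

How many copies of $\sxs$ must be added to a simply connected four-manifold before its smooth topology is governed by algebra? For intersection forms this is the subject of the $11/8$ conjecture, and the basic lower bound is due to Furuta.

\begin{thm}[Furuta \cite{Fu}]\label{furuta}
If a closed smooth spin four-manifold has intersection form $p(-E_8)\oplus q\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ with $p>0$, then $q\geq p+1$.
\end{thm}

Hopkins, Lin, Shi and Xu \cite{HLSX} found the best constant that the underlying equivariant homotopy problem can give. Manolescu \cite{Ma} and Lin \cite{L1} extended the inequality to manifolds with boundary, using Pin(2)-equivariant K-theory and KO-theory; see \cite{Hak} for recent computations. These bounds grow because the Euler class that records an $\sxs$ summand is not nilpotent in K-theory.

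The same question can be asked about diffeomorphisms. Let $V$ be a compact simply connected smooth four-manifold with connected boundary, and let $f$ be a diffeomorphism that is the identity near $\partial V$. The \emph{variation} of $f$ is the map $H_2(V,\partial V)\to H_2(V)$, $[x]\mapsto[x-f(x)]$. For a closed four-manifold $Z$, we define $f\#\id_Z$ by forming the connected sum near $\partial V$. The following theorem extends work of Kreck and Quinn \cite{Kr,Qu,GGHKP} in the closed case.

\begin{thm}[Saeki \cite{Sa}, Orson--Powell \cite{OP}]\label{OP}
Let $V$ and $f$ be as above.
\begin{enumerate}
\item $f$ is topologically isotopic to the identity rel boundary if and only if its variation vanishes.
\item In that case, for some $m$, the diffeomorphism $f\#\id$ of $V\# m(\sxs)$ is smoothly isotopic to the identity rel boundary.
\end{enumerate}
\end{thm}

The least such $m$ is the \emph{stabilization number} of $f$, and $f$ is \emph{exotic} if this number is positive. The first exotic diffeomorphisms were found by Ruberman \cite{Ru}, and one stabilization suffices in many examples \cite{AKMR}. Lin \cite{L2} proved that the Dehn twist on $K3\#K3$, shown to be exotic in \cite{KM}, survives one stabilization. Kang, Park and Taniguchi \cite{KPT} found a diffeomorphism of a contractible manifold that survives two. To our knowledge, no example on a simply connected manifold was known to survive three. For the parallel question about smooth structures, see \cite{Kang,Hay}.

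Our main result is that there is no uniform bound. The obstruction has the shape of Theorem \ref{furuta}.

\begin{thm}\label{main}
For every $n\geq1$ there are a compact simply connected spin four-manifold $V$ with connected boundary, and a diffeomorphism $f$ of $V$ equal to the identity near $\partial V$, with the following properties.
\begin{enumerate}
\item $f$ is topologically isotopic to the identity rel boundary.
\item Let $Z$ be a closed simply connected spin four-manifold. If $f\#\id_Z$ is smoothly isotopic to the identity, even by an isotopy that moves the boundary, then
\[
b^+(Z)+\tfrac18\sigma(Z)\geq n+1 .
\]
\end{enumerate}
In particular, $f$ remains exotic after $n$ stabilizations by $\sxs$.
\end{thm}

\begin{cor}\label{every}
Every non-negative integer occurs as a stabilization number.
\end{cor}

\begin{cor}\label{models}
Let $h_1,\dots,h_l$ be exotic diffeomorphisms of compact simply connected four-manifolds $U_1,\dots,U_l$ with connected boundary. Then there is an exotic diffeomorphism of another such manifold $V$ that is not isotopic to any product of copies of the $h_i^{\pm1}$, extended by the identity along embeddings $U_i\to V$.
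\end{cor}

The gauge-theoretic input is the following inequality, which reduces to Furuta's when $\rho=0$. The thresholds $3,5,6$ are chosen only for convenience.

\begin{thm}\label{cube}
Let $X$ be a closed simply connected smooth four-manifold with $\sigma(X)=-16\kappa-\rho$, where $\kappa\geq1$. For $y\in[0,6]^\rho$ and $1\leq i\leq\rho$, suppose we are given smooth families of embedded spheres
\[
E_i(y)\ \text{of square $-1$, for } y_i\leq 3,\qquad \Sigma_i(y)\ \text{of square $0$, for } y_i\geq5 .
\]
Assume that for each $y$ the spheres defined at $y$ are pairwise disjoint, that $\sum_i[E_i]$ is characteristic, and that $[\Sigma_i]\cdot[E_i]\neq0$ for all $i$. Then
\[
b^+(X)\geq 2\kappa+\rho+1 .
\]
\end{thm}

\begin{rmk}
We do not improve the known bounds towards the $11/8$ conjecture. The manifolds in Theorem \ref{main} are neither closed nor contractible, and we do not settle those cases.
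\end{rmk}

Here is the idea. We build a Whitney tower on $3k$ spheres of square $-1$. Its last layer of Whitney discs can be embedded after adding $3k$ copies of $\sxs$. Now take two copies of the tower. The same $3k$ summands can be used first for one copy and then for the other, in either order, and $f$ compares the two orders. An isotopy from $f$ to the identity would produce a cube of spheres for which Theorem \ref{cube} demands at least $4k+1$ summands.

Several ingredients have antecedents. Konno \cite{Ko} used configurations of surfaces that violate the adjunction inequality to control the boundary of a family of Seiberg--Witten equations. Rotating several sheets into each other along a neck is Bauer's device \cite{Ba}. Dai, Sasahira and Stoffregen \cite{DSS} used homotopies between the Bauer--Furuta maps of spin$^c$ structures that differ by a sphere. Our towers rely on the Norman trick \cite{No}, and the reuse of $\sxs$ summands is discussed by Hayden \cite{Hay}.

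The paper is organized as follows. Section 2 collects background. Section 3 proves Theorem \ref{cube}. Section 4 constructs the towers, and Section 5 constructs the diffeomorphism. Section 6 proves Theorem \ref{main} and its corollaries.

\section{Background}

\subsection{Pin(2)-equivariant K-theory}
Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$. As in \cite{L1}, $D$ is the real line on which $S^1$ acts trivially and $j$ acts by $-1$, and $H$ is the quaternions.

\begin{lem}[Furuta \cite{Fu}]\label{K}
Let $\kappa\geq1$. If a pointed $G$-map $(aD+(b+\kappa)H)^+\to(a'D+bH)^+$ sends $0$ to $0$, then $a'-a\geq2\kappa+1$.
\end{lem}
\begin{proof}
Otherwise we can enlarge the target so that $a'-a=2\kappa$. Smash the map with itself, and let $\alpha\in R(G)$ be the K-theoretic degree of the resulting map of complexified representations. Restricting to $0$ and taking the trace of $j$ gives $2^{a'+2b}=\alpha(j)\,2^{a+2b+2\kappa}$, so $\alpha(j)=1$. On $S^1$-fixed sets the map goes into a sphere of larger dimension, so $\alpha$ restricts to zero on $S^1$. Hence $\alpha$ is an integer multiple of $1-D\otimes\mathbb C$, and $\alpha(j)$ is even. This is a contradiction.
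\end{proof}

\subsection{Diffeomorphisms and Whitney discs}
A \emph{hyperbolic system of rank $N$} in a four-manifold $M$ is a union $R$ of $N$ disjoint pairs $(\alpha_i,\beta_i)$ of embedded spheres of square zero, where $\alpha_i$ meets $\beta_i$ transversely in one point. It determines a decomposition $M=M'\#N(\sxs)$, and $\pi_1(M\setminus R)=\pi_1(M)$.

\begin{fact}[Wall \cite{Wa}]\label{wall}
\begin{enumerate}
\item If $M$ is closed, simply connected and indefinite, then every automorphism of the intersection form of $M\#(\sxs)$ is induced by a diffeomorphism.
\item Let $M$ be simply connected, not necessarily compact, and let $\alpha$ be a sphere of a hyperbolic system in $M$. If $x\in H_2(M)$ is orthogonal to all of $H_2(M)$, then $v\mapsto v+(v\cdot\alpha)x$ is induced by a diffeomorphism with compact support in the interior of $M$.
\end{enumerate}
\end{fact}

Part (2) is a special case of Wall's transvections. It allows us to add arbitrary classes from the radical of the intersection form to the spheres of a hyperbolic system.

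\begin{fact}[\cite{Mo,GS}]\label{dissolve}
$K3\#\CP\cong4\CP\#19\CPb$, and $(\sxs)\#\CPb\cong\CP\#2\CPb$.
\end{fact}

We use three standard moves on a Whitney disc $\Delta$; see \cite[Chapters 1 and 2]{FQ}.
\begin{itemize}
\item \emph{Twisting} along a boundary arc changes the framing of $\Delta$ by one. It adds one intersection of $\Delta$ with the sheet containing that arc.
\item \emph{Pushing.} Suppose $\Delta$ meets the interior of a disc $A$ that has a boundary arc on a surface $E$. A finger move along $A$ replaces this point by two intersections of $\Delta$ with $E$. The case $A=\Delta$ is allowed.
\item \emph{Tubing.} Suppose $\Delta$ meets a connected surface $E$, and $T$ is an embedded sphere of square zero that misses $\Delta$ and meets $E$ once. Tubing $\Delta$ along an arc of $E$ into a parallel copy of $T$ removes the intersection point. The disc acquires the other intersections of $T$.
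\end{itemize}
Pushing and tubing preserve the framing and create no self-intersections. The guiding arcs are always chosen to avoid each other, all Whitney arcs and all other intersection points. Fingers, tubes and parallel copies are always taken sufficiently thin.

\section{Seiberg--Witten equations over a cube}

In this section we prove Theorem \ref{cube}. The $2^\rho$ spin$^c$ structures with $c_1=\sum\pm\mathrm{PD}[E_i]$ will sit at the corners of a cube of equations. At the center of the cube the spinor lives on the spin manifold obtained by blowing down. The spheres $\Sigma_i$ will exclude solutions over the boundary.

\subsection{Metrics}
The sets $\{(y,x):y_i\leq3,\ x\in E_i(y)\}$ are disjoint submanifolds of $[0,6]^\rho\times X$. Choose a connection on this trivial bundle that is tangent to them, and use parallel transport along segments starting at $0$. A segment that ends in $\{y_i\leq3\}$ stays in that set. We may therefore assume that $E_i(y)=E_i$ is constant. Then $X=X_0\#\rho\,\CPb$, where $X_0$ is spin and $\sigma(X_0)=-16\kappa$. Note that $\Sigma_i\cdot E_l=0$ for $l\neq i$.

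By compactness we can choose tubular neighborhoods $U_i$ of $E_i$, and smooth families of tubular neighborhoods $S^2\times D^2$ of $\Sigma_i(y)$, with the same disjointness properties as the spheres. Write $U_i=Z_i\cup N_i$, where $Z_i$ is a smaller tubular neighborhood and $N_i=S^3\times[0,1]$. Let $O_i\subset Z_i$ be a collar of $\partial Z_i$.

For a spin$^c$ connection whose determinant has curvature $iF$, we write the Lichnerowicz formula as
\begin{equation}\label{lich}
\langle \mathcal D^*\mathcal D\phi,\phi\rangle=\langle\nabla^*\nabla\phi,\phi\rangle+\tfrac s4|\phi|^2+\langle F^+,\mu(\phi)\rangle .
\end{equation}
Here $\mu$ is quadratic, and $|\mu(\phi)|=c|\phi|^2$ for a universal constant $c>0$.

We fix a \emph{standard} metric on $U_i$ that is a round cylinder on $O_i\cup N_i$. We also fix a connection for the spin$^c$ structure on $U_i$ with $c_1=\mathrm{PD}[E_i]$ that is the spin connection on $O_i\cup N_i$. We require its determinant curvature $i\eta_i$ to satisfy
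\begin{equation}\label{pos}
\tfrac s4-c|\eta_i^+|\geq\epsilon>0 .
\end{equation}
To obtain these, give punctured $\CPb$ a metric of positive scalar curvature with a cylindrical end. The $L^2$ harmonic form in the required class is anti-self-dual, because the intersection form is negative definite. It decays exponentially, so it can be cut off far down the end. We also fix a standard metric on the four-ball, cylindrical on a collar, with $s/4\geq\epsilon$.

Choose a smooth family of metrics on $X$, indexed by $y$, that is standard on $U_i$ when $y_i\leq3$. When $y_i\geq5$, we require it to be a product of a round sphere and a disc on the neighborhood of $\Sigma_i(y)$, and to contain a cylinder $S^2\times S^1\times[0,1]$ there. For a large number $L$, define $g_y$ by stretching these cylinders:
\begin{itemize}
\item the length of $N_i$ grows to $L$ as $y_i$ decreases from $3$ to $2$, and equals $L$ for $y_i\leq2$;
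\item the length of the cylinder around $\Sigma_i(y)$ grows to $L$ as $y_i$ increases from $5$ to $6$.
\end{itemize}
The stretched regions have positive scalar curvature. So, if $s_-$ denotes the negative part of the scalar curvature, then
\[
e_0=\frac1{4c}\,\sup_y\|s_-(g_y)\|_{L^2}
\]
does not depend on $L$.

\subsection{Spinors}
Let $t\in[-6,6]^\rho$, and put $y_i=|t_i|$. Let $O$ be the spin manifold obtained from $X$ by deleting all the $Z_i\setminus O_i$. Along the collar $O_i$ we will glue three outer pieces to three inner pieces:
\[
\text{outer: }\ O,\ B_i^+,\ B_i^-;\qquad\qquad\text{inner: }\ B_i^0,\ Z_i^+,\ Z_i^- .
\]
The $B$'s are balls with their spin structures. The $Z_i^\pm$ are copies of $Z_i$, with the spin$^c$ connection chosen above and its conjugate. Each piece has a collar identified with $O_i$. We give $O$ and $Z_i^{\operatorname{sign}t_i}$ the metric $g_y$, and all other pieces their standard metrics. This is unambiguous at $t_i=0$. As usual, we keep the Hermitian bundles fixed and let Clifford multiplication vary with the metric.

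Label the three sheets on each side by $0,+,-$, in the order listed. Let $M(t_i)\in SO(3)$ be the rotation through the angle $\frac\pi2\min(y_i,1)$ in the plane spanned by the labels $0$ and $\operatorname{sign}t_i$. A \emph{spinor at $t$} is a collection of spinors on all the pieces such that
\[
\phi_{\rm inner}=M(t_i)\,\phi_{\rm outer}\quad\text{on each }O_i .
\]

For $y_i\leq1$, all three sheets over $O_i$ have the same metric and connection. For $y_i\geq1$, the matrix $M(t_i)$ is a signed permutation that glues $O$ to $Z_i^{\operatorname{sign}t_i}$, and the remaining pieces form closed manifolds. In both cases the Dirac operators on the pieces preserve the matching condition. They define an operator $\mathcal D_t$ that is locally an ordinary Dirac operator. Thus elliptic theory, formula \eqref{lich} and integration by parts apply, with each collar counted once.

The spinors at $t$ in a given Sobolev class form the kernel of a norm-continuous family of surjective operators. So they form a Hilbert bundle over the cube, and $\mathcal D_t$ is a continuous family of Fredholm operators.

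The group $G$ acts on this bundle. The circle acts by scalars. The element $j$ sends $t$ to $-t$, exchanges the labels $+$ and $-$, and acts by the antilinear map $J$ with $J^2=-1$ that extends the quaternionic structure on the spin pieces. The family $\mathcal D_t$ is equivariant. At $t=0$ it is the Dirac operator of the disjoint union of $X_0$ and $2\rho$ copies of $\CPb$. On the latter it is invertible by \eqref{pos}. Hence
\begin{equation}\label{index}
\operatorname{ind}\mathcal D_0=\kappa H .
\end{equation}

\subsection{The equations}
The gauge field stays on $X$. We parametrize it by its curvature.

\begin{lem}\label{prim}
There is a linear operator $P$ from exact $2$-forms to $1$-forms on $X$, bounded from $L^2_m$ to $L^2_{m+1}$ for every $m\geq0$, such that $dP\omega=\omega$ and
\[
\|P\omega\|_{L^2(N_i)}\leq C\|\omega\|_{L^2(N_i)} .
\]
Here $N_i$ has length $L$, and $C$ is independent of $L$.
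\end{lem}
\begin{proof}
On $S^3\times[0,L]$ write the closed form $\omega$ as $\omega_1+d\tau\wedge\omega_2$. Let $\delta=d^*\Delta^{-1}$ on $S^3$. Since $H^1(S^3)=H^2(S^3)=0$, the form $\delta\omega_1-(\delta\omega_2)\,d\tau$ is a primitive of $\omega$. It satisfies the estimate slice by slice. So the primitive of least $L^2$ norm on $N_i$ also satisfies the estimate.

Let $a_0$ be the Hodge primitive of $\omega$ for a fixed metric on $X$. The primitive of least norm on $N_i$ is $a_0-du_i$, where $u_i$ solves a Neumann problem and has one more derivative than $a_0$. Extend $u_i$ to a neighborhood of $N_i$ by a bounded extension operator, with compact support there, and put $P\omega=a_0-\sum du_i$.
\end{proof}

Let $\theta(t)=\max(-1,\min(t,1))$ and $\eta_t=\sum_i\theta(t_i)\eta_i$. For an exact form $\omega$, put
\[
F=\eta_t+\omega,\qquad a=P\omega .
\]
Since $\int F\wedge F=-4\pi^2\sum\theta(t_i)^2$, we have
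\begin{equation}\label{energy}
\|F\|_{L^2}^2\leq2\|F^+\|_{L^2}^2+4\pi^2\rho .
\end{equation}

Choose $\chi_i\colon X\to[0,1]$ equal to $0$ on $Z_i$ and to $1$ outside $U_i$, with $|d\chi_i|\leq2/L$ when $N_i$ has length $L$. Let $\lambda$ equal $1$ on $[0,1]$ and $0$ on $[2,6]$, and be linear in between. Put
\[
\chi=1-\sum_i\lambda(y_i)(1-\chi_i).
\]
The union of $O$ and the pieces $Z_i^{\operatorname{sign}t_i}$ with $y_i\geq1$ is a subset of $X$ containing the support of $\chi$. We call it the \emph{main sheet}. Its determinant curvature is $i\eta_t$. Terms multiplied by $\chi$ will always refer to the main sheet. Define
\begin{equation}\label{SW}
\Psi(t,\omega,\phi)=\big(F^+-\chi\mu(\phi),\ \ \mathcal D_t\phi+\tfrac i2\chi\,a\cdot\phi\big).
\end{equation}
Here $\omega$ is an exact $L^2_3$ form, $\phi$ is a positive $L^2_4$ spinor at $t$, and the target is $L^2_3\oplus L^2_3$. If $j$ acts on forms by $-1$, then $\Psi$ is $G$-equivariant. It is the sum of the linear Fredholm family
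\[
\ell_t(\omega,\phi)=(\omega^+,\mathcal D_t\phi)
\]
and a compact map. By \eqref{index}, $\operatorname{ind}\ell_0=\kappa H-b^+(X)D$.

The map $\Psi$ is not gauge invariant where $d\chi\neq0$. The next proposition shows that the resulting error is harmless.

\begin{pro}\label{bound}
For $L$ sufficiently large, the following hold.
\begin{enumerate}
\item If some $y_i=6$, then $\|F^+\|_{L^2}>e_0+1$ for every $\omega$.
\item Every zero of $\Psi$ with $\|F^+\|_{L^2}\leq e_0+1$ satisfies $\|F^+\|_{L^2}\leq e_0$.
\item The set of such zeros is bounded in $L^2_3\oplus L^2_4$.
\end{enumerate}
\end{pro}
\begin{proof}
(1) The integral of $F$ over each sphere in the cylinder $S^2\times S^1\times[0,L]$ around $\Sigma_i(y)$ is $\pm2\pi\,\Sigma_i\cdot E_i\neq0$. So $\|F\|_{L^2}^2$ is at least a positive constant times $L$. Now apply \eqref{energy}.

(2) Let $\nabla'=\nabla+\frac i2\chi a$. On the main sheet, its determinant curvature is $i$ times
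\[
\eta_t+d(\chi a)=\chi F+(1-\chi)\eta_t+d\chi\wedge a .
\]
Elsewhere it is $\pm i\eta_l$ or $0$. Let $\Omega$ consist of everything outside the main sheet, together with the part of the main sheet over those $U_i$ with $y_i\leq2$. Then \eqref{pos} holds on $\Omega$, and $\chi=1$ outside $\Omega$. Put
\[
I=\|\nabla'\phi\|^2_{L^2}+\epsilon\int_\Omega|\phi|^2 .
\]
At a zero of $\Psi$ we have $\langle\chi F^+,\mu(\phi)\rangle=|F^+|^2$. Integrating \eqref{lich} gives
\[
I+\|F^+\|_{L^2}^2\leq\frac14\int_{X\setminus\Omega}s_-|\phi|^2+c\int|d\chi|\,|a|\,|\phi|^2 .
\]

Outside $\Omega$ we have $c|\phi|^2=|F^+|$, so the first term on the right is at most $e_0\|F^+\|_{L^2}$. The second term is supported on necks $N_i\subset\Omega$ of length $L$, where $\omega=F$. On such a neck, the Sobolev and Kato inequalities give $\|\phi\|_{L^4(N_i)}^2\leq C'I$, uniformly in $L$. By Lemma \ref{prim} and \eqref{energy}, the second term is therefore at most
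\[
\frac{2c}L\sum_i\|a\|_{L^2(N_i)}\|\phi\|^2_{L^4(N_i)}\leq\frac{C''}L\big(\|F^+\|_{L^2}+1\big)I ,
\]
where the sum is over these necks and $C''$ is independent of $L$. If $L\geq2C''(e_0+2)$, we obtain
\begin{equation}\label{final}
\tfrac12I+\|F^+\|_{L^2}^2\leq e_0\|F^+\|_{L^2},
\end{equation}
which proves (2).

(3) Now $L$ is fixed, and constants may depend on it. By \eqref{energy}, $a$ is bounded in $L^2_1\subset L^4$. By \eqref{final} and the first equation, $\phi$ is bounded in $L^2$. Since $\langle\chi F^+,\mu(\phi)\rangle\geq0$, formula \eqref{lich} gives
\[
\Delta|\phi|^2\leq C(1+|a|)\,|\phi|^2
\]
for the positive Laplacian $\Delta$. The potential is bounded in $L^4$, and $4$ exceeds half the dimension. So Moser iteration bounds $\phi$ in $L^\infty$. The Dirac equation then bounds $\phi$ in $L^4_1$. An exact form is controlled in each $L^2_m$ by its self-dual part, so the first equation bounds $\omega$ in $L^2_1$ and $a$ in $L^2_2$. The usual bootstrap gives bounds in all Sobolev norms.
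\end{proof}

\subsection{Proof of Theorem \ref{cube}}
Trivialize the Hilbert bundles equivariantly over the cube. For a large radius $R_0$, let
\[
\mathcal N=\{(t,\omega,\phi):\ \|F^+\|_{L^2}\leq e_0+1,\ \|(\omega,\phi)\|\leq R_0\}.
\]
This set is closed, bounded and $G$-invariant, and it contains the origin in its interior. By Proposition \ref{bound}, it does not meet the boundary of the cube, and $\Psi$ has no zero on its frontier.

We apply finite-dimensional approximation \cite{Fu,BF}. Choose increasing finite-dimensional $G$-subspaces $\mathcal W_m$ of the target, with dense union, that surject onto $\operatorname{coker}\ell_t$ for all $t$. Let $p_m$ be the orthogonal projections. The spaces $\ell_t^{-1}(\mathcal W_m)$ form a $G$-vector bundle $\mathcal V_m$ over the cube. On it consider the map
\[
\Psi_m=\ell+p_m(\Psi-\ell)\colon\mathcal V_m\to\mathcal W_m .
\]
For large $m$, this map has no zero on the frontier of $\mathcal N$. Indeed, $\ell$ is Fredholm and $\Psi-\ell$ is compact, so a sequence of such zeros would subconverge to a zero of $\Psi$ on the frontier.

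The bundle $\mathcal V_m$ is equivariantly trivial, and the open cube is $G$-homeomorphic to $\rho D$. The collapse construction applied to $\Psi_m$ on $\mathcal N\cap\mathcal V_m$ thus gives a pointed $G$-map
\[
\big((\rho+a_0)D+(b_0+\kappa)H\big)^+\longrightarrow\big((a_0+b^+(X))D+b_0H\big)^+
\]
for some integers $a_0,b_0\geq0$. It sends $0$ to $0$. Lemma \ref{K} gives $b^+(X)-\rho\geq2\kappa+1$. \qed

\section{Whitney towers}

Fix $k\geq1$, and put $r=3k$.

\begin{pro}\label{tower}
There is a closed simply connected four-manifold $X$, with $b^+(X)=r+3k$ and $\sigma(X)=-16k-r$, that contains the following.
\begin{enumerate}
\item Embedded spheres $A_1,E_2,\dots,E_r$ of square $-1$ whose sum is characteristic. For $2\leq j\leq r$, a union $A_j$ of disjoint framed embedded Whitney discs that pair all the points of the transverse intersection $A_{j-1}\cap E_j$. Apart from these points and the inclusions $\partial A_j\subset A_{j-1}\cup E_j$, these surfaces are disjoint. If
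\[
K_j=A_1\cup\dots\cup A_j\cup E_2\cup\dots\cup E_r ,
\]
then $X\setminus K_r$ is simply connected.
\item Disjoint embedded spheres $\Sigma_1,\dots,\Sigma_r$ of square zero. Among the surfaces in (1), $\Sigma_1$ meets only $A_1$, and $\Sigma_j$ meets only $E_j$ for $j\geq2$. The numbers $\Sigma_1\cdot A_1$ and $\Sigma_j\cdot E_j$ are nonzero.
\item Hyperbolic systems $R$ and $R'$ of rank $3k$ whose corresponding spheres are homologous in $X$. The system $R$ misses $K_{r-1}$ and all the $\Sigma_j$, and the system $R'$ misses $K_r$.
\end{enumerate}
\end{pro}

We first set up the spheres, and then move $A_1,A_2,\dots$ off $R$ one at a time.

\subsection{The initial configuration}
Let $X^+=kK3\#(\sxs)\#\CPb$, and let $S_0$ be the exceptional sphere. By Fact \ref{dissolve},
\[
X^+\cong Y\#3k(\sxs),\qquad Y=\CP\#(16k+2)\CPb .
\]
The lattice $H_2(kK3)$ contains a sum of $3k$ hyperbolic planes. It is orthogonal to $S_0$, and its orthogonal complement in $H_2(X^+)$ is isometric to $H_2(Y)$. By Fact \ref{wall}(1), we can choose the decomposition above so that its hyperbolic system $R$ spans this sum. Then $[S_0]\in H_2(Y)$.

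The spheres of square zero in $Y$ obtained by tubing a line to an exceptional sphere, with either orientation, span $H_2(Y;\mathbb Q)$. So one of them, say $\Sigma_1$, has $\Sigma_1\cdot S_0\neq0$. It misses $R$, and some sphere in $Y$ meets it exactly once.

Let $X=X^+\#(r-1)(\CP\#2\CPb)$, and index the new summands by $2\leq j\leq r$. In the $j$th summand, let $h_j$ be a line and let $E_j,e_j$ be the exceptional spheres. Let $T_j$ be the proper transform of a line through the point blown up to $E_j$. It has square zero, meets $h_j$ and $E_j$ once each, and misses $e_j$. Let $A_1$ be the sphere obtained by tubing $S_0$ to all the $h_j$ and $e_j$. Then $A_1$ has square $-1$, misses every $E_j$, and meets every $T_j$ once. The class $A_1+\sum E_j$ is characteristic, and $X$ has the stated $b^+$ and signature.

Blowing down $A_1,E_2,\dots,E_r$ gives $kK3\#r(\sxs)$. To see this, argue one summand at a time. Slide a $(-1)$-framed unknot over a $(+1)$-framed and a $(-1)$-framed unknot, and then blow it down. What remains is a Hopf link with framings $2$ and $0$, which describes $\sxs$.

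The classes of $R$ lie in the homology of this blow-down. Their orthogonal complement there is isometric to $H_2(kK3)$. Since $r=3k$, Fact \ref{wall}(1) provides a hyperbolic system $R'$ in the blow-down that represents the same classes. We regard $R'$ as a subset of $X\setminus K_1$.

Put $\mathcal T=\Sigma_1\cup T_2\cup\dots\cup T_r$. The complement of $K_1\cup\mathcal T$ is simply connected, because its fundamental group is normally generated by meridians, and these die in turn:
\begin{itemize}
\item a push-off of $e_2$ kills the meridian of $A_1$;
\item a push-off of $T_j$ then kills that of $E_j$;
\item a push-off of $E_j$ then kills that of $T_j$;
\item the sphere dual to $\Sigma_1$ then kills that of $\Sigma_1$.
\end{itemize}

\subsection{The induction}
The spheres $E_j$, $T_j$ and $\Sigma_1$ remain fixed from now on. Put $K_0=E_2\cup\dots\cup E_r$. We say that \emph{stage $j$} is reached if we have $A_1,\dots,A_j$, $R$ and $R'$ with the following properties.
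\begin{enumerate}
\item[(a)] $A_1,\dots,A_j$ are as in Proposition \ref{tower}(1), and $A_j$ misses $E_i$ for $i>j$. The sphere $A_1$ meets each $T_i$ once and is transverse to $\Sigma_1$. The discs $A_2,\dots,A_j$ miss $\mathcal T$.
\item[(b)] $X\setminus(K_j\cup\mathcal T)$ is simply connected.
\item[(c)] $R$ misses $K_{j-1}\cup\mathcal T$, and $R'$ misses $K_j$. Both represent their original classes in $H_2(X)$.
\end{enumerate}
We have reached stage $1$. Suppose we have reached stage $j<r$. Let $M=X\setminus(K_{j-1}\cup\mathcal T)$. By (b), both $M$ and $M\setminus R$ are simply connected.

\smallskip
\emph{Step 1: algebraic intersections.} We arrange that each sphere of $R$ has zero intersection number with each component of $A_j$. For $j=1$ this already holds. For $j\geq2$, take the Clifford torus at one corner of each disc of $A_j$. It lies in $M$, meets that disc once, and misses the other discs. It is null-homologous in $X$, so it lies in the radical of $H_2(M)$. By Fact \ref{wall}(2), we can replace $R$ by its image under a diffeomorphism supported in $M$ that adds suitable multiples of these tori to its spheres. Property (c) is preserved.

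\smallskip
\emph{Step 2: Whitney discs for $A_j\cap R$.} Make this intersection transverse. Pair its points, and choose disjoint Whitney circles missing $K_{j-1}\cup\mathcal T$. They bound immersed discs $\Delta$ with interiors in $M\setminus R$. We modify these discs as follows.
\begin{itemize}
\item Twist along the boundary arcs on $A_j$ until the discs are framed.
\item Push all their mutual intersections and self-intersections across those arcs. The discs are now disjoint and embedded, and their interiors meet only $A_j$.
\item If $j\geq2$, push these intersections across $\partial A_j$ to $E_j$, and remove them by tubing into copies of $T_j$. For every $j$, the interiors now meet only $A_1$.
\item Remove the intersections with $A_1$ by tubing into copies of $T_{j+1}$.
\end{itemize}
All of these moves avoid $R$ and $\mathcal T$. We obtain disjoint framed embedded Whitney discs $\Delta$ for $A_j\cap R$. Their interiors meet $K_j\cup R\cup\mathcal T$ only in transverse intersections with $E_{j+1}$. We may assume that they are transverse to $R'$.

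\smallskip
\emph{Step 3: moving $A_j$.} Choose disjoint arcs in $\Delta$, missing $R'$, that join the boundary arcs on $A_j$ to the points of $\Delta\cap E_{j+1}$. Perform finger moves of $A_j$ along them, through $E_{j+1}$. Let $A_{j+1}$ consist of the small Whitney discs that undo these finger moves.

The complex $K_{j+1}\cup\mathcal T$ is a spine of a regular neighborhood of the union of the old $K_j\cup\mathcal T$ and the arcs. So its complement is simply connected, and $K_{j+1}$ misses $R'$.

What remains of $\Delta$ is a system of framed Whitney discs for $A_j\cap R$ that misses $K_{j-1}\cup\mathcal T$. The Whitney moves along these discs are realized by an ambient isotopy supported in $M$. Apply this isotopy to $A_j$, $A_{j+1}$ and $R'$, but not to $R$. Now $A_j$ misses $R$, and stage $j+1$ is reached.

\begin{proof}[Proof of Proposition \ref{tower}]
Stage $r$ provides everything except the spheres $\Sigma_j$ for $j\geq2$. To build $\Sigma_j$, take a parallel copy of $\Sigma_1$, and remove all its intersections with $A_1$ by tubing into parallel copies of $T_j$. The result is an embedded sphere of square zero. It misses $R$ and all the surfaces in (1) except $E_j$, and $\Sigma_j\cdot E_j=\pm\Sigma_1\cdot A_1\neq0$. Using different parallel copies and disjoint arcs for different $j$ makes $\Sigma_1,\dots,\Sigma_r$ disjoint.
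\end{proof}

\section{The diffeomorphism}

Let $C$ be a thin regular neighborhood of $K_{r-1}$, with arcs added if necessary to make it connected. We choose $C$ disjoint from $R$ and $R'$. Then $W=X\setminus\operatorname{int}C$ has connected boundary. It is simply connected by Proposition \ref{tower}(1), and it is spin because it misses a characteristic cycle.

Let $W_1$ and $W_2$ be obtained from $W$ by splitting off the summands determined by $R$ and by $R'$ respectively. Put $X_i=C\cup W_i$. Then
\begin{equation}\label{numbers}
b^+(X_i)=r,\qquad\sigma(X_i)=-16k-r .
\end{equation}
The manifold $X_1$ contains the spheres $\Sigma_j$, and $X_2$ contains the top discs $A_r$.

Let $Q$ be $\#3k(\sxs)$ with an open ball removed. We have $W_1\natural Q\cong W\cong W_2\natural Q$ rel boundary. The classes of $R$ and $R'$ in $H_2(W)$ differ by classes that vanish in $H_2(X)$, and such classes lie in the radical. By Fact \ref{wall}(2), there is therefore a diffeomorphism
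\[
g\colon W_1\natural Q\longrightarrow W_2\natural Q
\]
that is the identity near the boundary and induces the identity on $H_2(Q)$.

Take a second copy of everything except $Q$, and mark it with a star. For $i,j\in\{1,2\}$ define
\[
V_{ij}=W_i\natural Q\natural W_j^*,\qquad X_{ij}=V_{ij}\cup(C\natural C^*)=X_i\#3k(\sxs)\#X_j^* .
\]
The sums are formed away from the spheres $\Sigma_l,\Sigma_l^*$ and the discs $A_r,A_r^*$. Extend $g$ by the identity over $W_j^*$, and extend $g^*$ by the identity over $W_i$. This gives two diffeomorphisms
\[
G_0=g^*\circ g,\qquad G_1=g\circ g^*\colon\ V_{11}\longrightarrow V_{22},
\]
both equal to the identity near the boundary. We set
\[
f=G_1^{-1}\circ G_0\colon V_{11}\longrightarrow V_{11}.
\]

\begin{lem}\label{top}
$f$ is topologically isotopic to the identity rel boundary.
\end{lem}
\begin{proof}
By Theorem \ref{OP}, it suffices to show that $G_0(x)-G_1(x)$ is null-homologous in $V_{22}$ for each relative cycle $x$. This is clear for cycles in $Q$.

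Let $x$ be a relative cycle in $W_1$. Then $g(x)$ has zero intersection with $H_2(Q)$, and $H_1(W_2)=0$. So $g(x)$ differs by a boundary from a chain $\tilde x$ in $W_2$ with $\partial\tilde x=\partial x$. The map $g^*$ fixes both $x$ and $\tilde x$. Hence $G_0(x)$ and $G_1(x)$ both differ from $\tilde x$ by boundaries. Relative cycles in $W_1^*$ are treated symmetrically.
\end{proof}

Extend $G_0$ and $G_1$ by the identity over $C\natural C^*$. Since $g$ fixes $\Sigma_j^*$, and $g^*$ preserves the complement of the unstarred summand, we get the first of the following two statements. The second is symmetric.
\begin{equation}\label{key}
G_0(\Sigma_j^*)\ \text{misses}\ C\cup W_2,\qquad G_1(\Sigma_j)\ \text{misses}\ C^*\cup W_2^* .
\end{equation}

\section{Proof of Theorem \ref{main}}

\subsection{A chain of isotopies}
We work in $X_2$. For $2\leq j\leq r$, let $E_j[s]$, $0\leq s\leq1$, be the Whitney move of $E_j$ along $A_j$. It is an isotopy supported in a neighborhood $B_j$ of $A_j$, with
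\[
E_j[0]=E_j,\qquad E_j[1]\cap A_{j-1}=\emptyset .
\]
Put $E_1[s]=A_1$ for all $s$.

Choose $B_r,B_{r-1},\dots,B_2$ in this order. Take $B_j$ so thin that it misses every surface of the tower, and every previously chosen neighborhood, that $A_j$ misses. For $j<r$, take it so thin that it lies in $C$ and misses $E_{j+1}[1]$ and all the $\Sigma_l$ other than $\Sigma_j$. Since $E_j[s]\subset E_j\cup B_j$, Proposition \ref{tower} gives the following.
\begin{enumerate}
\item[(C1)] $E_i[s]\cap E_j[s']=\emptyset$ if $j\geq i+2$. For $j=i+1$ the same holds if $s'=1$, or if $i\geq2$ and $s=0$.
\item[(C2)] If $i<r$ or $s=0$, then $E_i[s]$ lies in $C$ and misses $\Sigma_j$ for all $j\neq i$.
\end{enumerate}

Choose $3<\tau_1<\dots<\tau_r<4$. For $i\geq2$, choose a smooth function $b_i\colon[0,6]\to[0,1]$ equal to $1$ on $[0,\tau_{i-1}]$ and to $0$ on $[\tau_i,6]$. For $y\in[0,6]^r$ put
\[
s_i(y)=\prod_{j<i}b_i(y_j),\qquad E_i(y)=E_i[s_i(y)]\quad\text{for }y_i\leq3 .
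\]

\begin{lem}\label{chain}
For each $y$, the spheres $E_i(y)$ that are defined are pairwise disjoint. If $\max_jy_j\geq4$, they all lie in $C$, and $E_i(y)$ misses $\Sigma_j$ for $j\neq i$.
\end{lem}
\begin{proof}
By (C1), we need only consider $E_i(y)$ and $E_{i+1}(y)$ when $s_{i+1}(y)<1$. In that case $y_j>\tau_i$ for some $j\leq i$. Since $y_i\leq3$, we have $j<i$. So $i\geq2$ and $s_i(y)=0$, and (C1) applies.

If $\max_j y_j\geq4$ and $E_r(y)$ is defined, then $y_j\geq4$ for some $j<r$. So $s_r(y)=0$, and the second statement follows from (C2).
\end{proof}

\subsection{Isotopies that fix the boundary}

\begin{pro}\label{rel}
Let $Z$ be a closed simply connected spin four-manifold. If $f\#\id_Z$ is smoothly isotopic to the identity of $V_{11}\#Z$ rel boundary, then $b^+(Z)+\sigma(Z)/8\geq k+1$.
\end{pro}
\begin{proof}
The hypothesis gives an isotopy of diffeomorphisms
\[
G_u\colon X_{11}\#Z\longrightarrow X_{22}\#Z,\qquad 0\leq u\leq1,
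\]
from $G_0\#\id$ to $G_1\#\id$, with every $G_u$ equal to the identity on $C\natural C^*$. We use it to construct a cube of spheres in $X_{22}\#Z$, with $\rho=2r$.

Write a point of the cube as $(y,y^*)$, and put $m=\max_j y_j$ and $m^*=\max_j y_j^*$. The $(-1)$-spheres are $E_i(y)\subset C\cup W_2$ and $E_i^*(y^*)\subset C^*\cup W_2^*$. By Lemma \ref{chain} they are disjoint whenever they are defined, and the sum of their classes is characteristic.

Choose a smooth function $u$ from the cube to $[0,1]$ such that
\[
u=0\ \text{ if } m\leq4\text{ and }m^*\geq5,\qquad u=1\ \text{ if } m\geq5\text{ and }m^*\leq4 .
\]
The spheres of square zero are
\[
G_{u(y,y^*)}(\Sigma_j)\ \text{ for }y_j\geq5,\qquad G_{u(y,y^*)}(\Sigma_j^*)\ \text{ for }y_j^*\geq5 .
\]
They are pairwise disjoint, because they are images of disjoint spheres under a single diffeomorphism.

We check that they miss the $(-1)$-spheres. Suppose $y_j\geq5$, so that $m\geq5$.
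\begin{itemize}
\item By Lemma \ref{chain}, each sphere $E_i(y)$ that is defined lies in $C$ and misses $\Sigma_j$. Since $G_u$ is the identity on $C$, it also misses $G_u(\Sigma_j)$.
\item If $m^*\geq4$, the spheres $E_i^*(y^*)$ lie in $C^*$, which $G_u(\Sigma_j)$ misses.
\item If $m^*\leq4$, then $u=1$. By \eqref{key}, $G_1(\Sigma_j)$ misses all of $C^*\cup W_2^*$.
\end{itemize}
The case $y_j^*\geq5$ is symmetric. Finally, $E_j[0]\subset C$ is fixed by $G_u$, so $G_u(\Sigma_j)\cdot E_j[0]=\Sigma_j\cdot E_j[0]\neq0$. The same holds for the starred spheres.

By \eqref{numbers}, the manifold $X_{22}\#Z$ has
\[
b^+=2r+3k+b^+(Z),\qquad\sigma=-16\kappa-2r,\qquad\text{where }\kappa=2k-\sigma(Z)/16 .
\]
If $\kappa\leq0$, then $b^+(Z)\geq\sigma(Z)\geq32k$, and the conclusion is clear. Otherwise Theorem \ref{cube} gives
\[
2r+3k+b^+(Z)\geq4k-\tfrac18\sigma(Z)+2r+1 ,
\]
which is the desired inequality.
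\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Take $k=n$. It remains to deal with isotopies that move the boundary. Let $M=\partial V_{11}$. By \cite[Section 5]{AR}, there is a cobordism $Y$ from $M$ to a hyperbolic three-manifold $M'$ with two properties. The group $\pi_1(Y)$ is normally generated by $\pi_1(M)$, and $Y\cup_{M'}Y'\cong M\times[0,1]$ for some cobordism $Y'$.

Put $V=V_{11}\cup_MY$, and extend $f$ by the identity. Then $V$ is simply connected. It is spin, since it embeds in $V\cup Y'\cong V_{11}$. Statement (1) follows from Lemma \ref{top}.

The identity component of $\operatorname{Diff}(M')$ is contractible \cite{Ga}. So if $f\#\id_Z$ is isotopic to the identity of $V\#Z$, then it is isotopic to the identity rel boundary. Extending such an isotopy by the identity over $Y'$ gives an isotopy of $V_{11}\#Z$ rel boundary. Proposition \ref{rel} now gives (2).
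\end{proof}

\begin{proof}[Proof of Corollary \ref{every}]
Given $m$, take $f$ from Theorem \ref{main} with $n\geq m$. Its stabilization number $m_0$ is finite by Theorem \ref{OP}, and it exceeds $n$. The diffeomorphism $f\#\id$ of $V\#(m_0-m)(\sxs)$ has stabilization number $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{models}]
Let $n$ be the largest stabilization number of the $h_i$, and take $(V,f)$ from Theorem \ref{main}. For any embedding of $U_i$ in the interior of $V$, the complement is connected, and the extension of $h_i$ is the identity there. So the $n$ summands can be moved through the complement from a collar of $\partial V$ to a collar of $\partial U_i$. Hence each extension becomes isotopic to the identity after $n$ stabilizations. The same is then true of any product of these extensions and their inverses, but it is not true of $f$.
\end{proof}

\end{document}
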